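\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathbb M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\epsilon}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}

\title{Long-time behavior and eventual regularity for the 3D isentropic compressible Navier--Stokes equations without a density bound}
\author{Claude}
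\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study large solutions of the isentropic compressible Navier--Stokes equations in $\R^3$ with positive far-field density and arbitrary physical viscosities. For adiabatic exponents $\gamma>27/22$ we prove the following.
\begin{itemize}
\item Every global classical solution with positive initial density has uniform upper and lower density bounds, and its derivatives up to order three decay at the rates of the linearized system. This removes both the assumption $\sup_t\|\rho\|_{L^\infty}<\infty$ and the restriction $2\mu>\lambda$ from a theorem of Wu and Zhong (arXiv:2407.17439).
\item Every finite-energy weak solution has bounded density and H\"older continuous velocity after a finite time, and its energy decays at the linear rate. This is a compressible counterpart of Leray's theorem on eventual regularity.
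\end{itemize}
For the remaining $\gamma>1$ the same conclusions hold if $\rho-1$ stays bounded in $L^3$. The proof combines a relative energy estimate iterated over scales with a determinant estimate for the mass--momentum tensor.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Consider the system
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P=Lu,\qquad L=\mu\Delta+(\mu+\lambda)\nabla\dv,
\end{cases}
\end{equation}
in $\R^3$, with $(\rho,u)\to(1,0)$ at spatial infinity. The pressure is $P=\rho^\gamma$ with $\gamma>1$, and the viscosities satisfy $\mu>0$, $2\mu+3\lambda\ge0$.

Global solutions near equilibrium were constructed by Matsumura and Nishida \cite{MN} and by Hoff \cite{Hoff}. Huang, Li and Xin \cite{HLX} allowed vacuum and large oscillations, provided the energy is small in terms of stronger norms of the data, including $\|\rho_0\|_{L^\infty}$. For large data, weak solutions go back to Lions \cite{Lions} and to Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} ($\gamma>3/2$). Two recent preprints lower the exponent: Hong, Peng and Zhu \cite{HPZ} treat $\gamma>4/3$ on the torus, and Liu and Zhang \cite{LZ} treat $\gamma>9/8$ for finite mass. The density of a smooth solution can become infinite in finite time \cite{MRRS}.

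In bounded domains weak solutions converge to equilibrium \cite{FP}, exponentially fast in the energy norm \cite{PS,SX}. These results give no pointwise bound for the density. In $\R^3$, He, Huang and Wang \cite{HHW} obtained decay rates for large strong solutions whose density is assumed to be bounded in $C^\alpha$ uniformly in time; see \cite{GWY} for higher derivatives. Wu and Zhong \cite[Theorem 1.1]{WZ} weakened this assumption. They proved a lower density bound, uniform $H^3$ bounds and the linear decay rates up to order two, under the conditions
\begin{equation}\label{old}
2\mu>\lambda,\qquad \sup_{t\ge0}\|\rho(t)\|_{L^\infty}<\infty .
\end{equation}
This is the closest earlier result known to us.

For incompressible fluids no a priori assumption is needed: Leray \cite{Leray} showed that his weak solutions are regular after some time. His argument starts from a time at which $\|\nabla u\|_{L^2}$ is small. For \eqref{ns} such a time is of no immediate use, because the density may be arbitrarily large on a small set. We show that the conclusion nevertheless survives, and that \eqref{old} can be dropped.

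\subsection{Main results}

We write $\|\cdot\|_m$ for the norm of $L^m(\R^3)$, $D^1=\{\phi\in L^6:\nabla\phi\in L^2\}$, and $\Pi_\delta$ for the Fourier projection onto $\{|\xi|\le\delta\}$. Put $\nu=2\mu+\lambda$, $\sigma=P-1$, $\dot\phi=\phi_t+u\cdot\nabla\phi$, and
\[
a(\phi,\psi)=\int\mu\nabla\phi:\nabla\psi+(\mu+\lambda)\dv\phi\dv\psi,\qquad
(\phi,\psi)_\rho=\int\rho\,\phi\cdot\psi,\qquad\|\phi\|_\rho^2=(\phi,\phi)_\rho .
\]
The energy is
\[
E(t)=\frac12\|u\|_\rho^2+\int G(\rho),\qquad G(\rho)=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma-1}.
\]
Our standing hypothesis is
\begin{equation}\label{H}
\gamma>\frac{27}{22},\qquad\text{or}\qquad\gamma>1\ \text{ and }\ \sup_{t>0}\|\rho(t)-1\|_3\le N<\infty. \tag{H}
\end{equation}
A global classical solution is a solution with $(\rho-1,u)\in C([0,\infty);H^3)$ and $u\in L^2_{\rm loc}([0,\infty);H^4)$.

\begin{Theorem}\label{thm1}
Let $(\rho,u)$ be a global classical solution of \eqref{ns} with $\inf\rho_0>0$, and assume \eqref{H}. Then the following hold, with constants depending on the solution.

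(1) {\bf (Bounds for the density)} There are constants such that $0<\underline\rho\le\rho\le\overline\rho<\infty$ on $[0,\infty)\times\R^3$.

(2) {\bf (Uniform bound)} $\|(\rho-1,u)(t)\|_{H^3}\to0$ as $t\to\infty$, and
\[
\sup_{t\ge0}\|(\rho-1,u)(t)\|_{H^3}^2+\int_0^\infty\big(\|\nabla\rho\|_{H^2}^2+\|\nabla u\|_{H^3}^2\big)\,\mathrm dt<\infty .
\]

(3) {\bf (Decay)} If $(\rho_0-1,u_0)\in\dot B^{-s}_{2,\infty}$ with $0<s\le\frac32$, then
\[
\|\nabla^k(\rho-1,u)(t)\|_2\le C(1+t)^{-\frac{k+s}2},\qquad k=0,1,2,3 .
\]
\end{Theorem}

\begin{Remark}
For $\gamma>27/22\approx1.227$, which includes $\gamma=5/3$, $7/5$ and $4/3$, the only assumption on the solution is that it exists. A bounded density satisfies the $L^3$ condition in \eqref{H} by the energy inequality, so the hypotheses are weaker than \eqref{old} for every $\gamma>1$. The rate for $k=3$ is not contained in \cite{WZ}. For small solutions such top-order rates are known, see \cite{GLY}.
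\end{Remark}

Theorem \ref{thm1} rests on a result for weak solutions, which may contain vacuum.

\begin{Definition}
Let $W_0=(\rho_0-1,m_0)$ be initial data for $(\rho-1,\rho u)$ with finite energy $E_0$. A finite-energy weak solution is a distributional solution of \eqref{ns} with these data such that $\rho\ge0$, $u\in L^2(0,\infty;D^1)$, $E(t)\le E_0$, and
\begin{equation}\label{weak}
E'+a(u,u)\le0,\qquad \beta(\rho)_t+\dv(\beta(\rho)u)+(\rho\beta'(\rho)-\beta(\rho))\dv u=0
\end{equation}
in distributions, for every $\beta\in C^1[0,\infty)$ that is constant for large $\rho$.
\end{Definition}

We identify $E$ with its nonincreasing representative. Other statements about weak solutions hold for almost every $t$.

\begin{Theorem}\label{thm2}
Let $(\rho,u)$ be a finite-energy weak solution, and assume \eqref{H}.

(1) {\bf (Decay of the energy)} $E(t)\to0$ as $t\to\infty$. If $\|\Pi_\delta W_0\|_2\le N_0\delta^s$ for some $0<s\le\frac32$ and all $0<\delta\le1$, then $E(t)\le C(1+t)^{-s}$.

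(2) {\bf (Eventual regularity)} There are $p>3$ and $C_*,T_*<\infty$ such that
\begin{equation}\label{reg}
\|\rho(t)\|_\infty+\|u(t)\|_{H^1}+\|u(t)\|_{W^{1,p}}\le C_*\qquad\text{for }t>T_* .
\end{equation}

Here $p$ and $C_*$ depend only on $\mu,\lambda,\gamma$ (and $N$, in the second case of \eqref{H}). The constants $C$ and $T_*$ depend also on the initial data, but not on the particular weak solution.
\end{Theorem}

\begin{Remark}
Part (2) comes from Proposition \ref{small}: if the energy is below a fixed threshold, then \eqref{reg} holds two time units later. In contrast with \cite{Hoff,HLX}, no stronger norm of the data enters.
\end{Remark}

\begin{Remark}
We make no claim about existence of solutions. We also do not know whether the $L^3$ condition can be removed for $1<\gamma\le27/22$. The only place where this exponent is decisive is Lemma \ref{dense}, which prevents kinetic energy from hiding in very dense regions. The same difficulty limits the existence theory in \cite{HPZ,LZ}.
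\end{Remark}

\subsection{Strategy of the proofs}

We first show that $\rho$ is integrable in space-time with an exponent above $3/2$. The method is Serre's compensated integrability \cite{Serre}: the equations are tested with a semiconvex function whose Hessian has large determinant on the dense set. The idea of capping this Hessian, so that it can be paired with the viscous stress, is due to Hong, Peng and Zhu \cite{HPZ}; a projected determinant estimate with viscous stress appears in \cite{LZ}. Our test function is built in space-time and vanishes off a set of small measure. This makes the estimate valid for every weak solution and on short time intervals. Fourier splitting \cite{Schonbek,Wiegner} then gives $E(t)\to0$.

The main step is to pass from small energy to regularity. At scale $\tau$ we cut the pressure at height about $1/\tau$ and write $u=v+w$. The regular part $v$ consists of the field generated by the truncated pressure, as in the effective flux method \cite{Hoff}, and a resolvent approximation of the rest. We estimate the relative energy (cf.\ \cite{FJN}) of $w$ and of the excess pressure. The truncated pressure makes $v$ expand wherever the density is high, so the excess is damped at a rate close to $1/\tau$. An induction shows that the relative energy is of order almost $\tau^2$ at all dyadic scales after a finite time. This bounds $\nabla u$ in some $L^p$ with $p>3$. The commutator identity of Lions and Desjardins \cite{Lions,Des} then bounds the density.

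For classical solutions it remains to control $\|\nabla u\|_\infty$. We use a Dini norm of the density, which grows only linearly in $\int\|\nabla u\|_\infty\,\mathrm dt$, as in Vishik's estimate \cite{Vishik}.

\subsection{Structure of the paper}

Section \ref{sec2} contains elementary lemmas. The a priori estimates for weak solutions are in Section \ref{sec3}, and the theorems are proved in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

In Sections \ref{sec2} and \ref{sec3}, $(\rho,u)$ is a finite-energy weak solution satisfying \eqref{H}. Constants depend on $\mu,\lambda,\gamma,N$ and an upper bound for $E_0$.

The function $G$ is comparable to $(\rho-1)^2$ for $\rho\le2$ and to $P$ for $\rho\ge2$. In particular $|\{\rho<\frac12\}|\le CE$. Applying Sobolev's inequality on this set, and $|\rho-1||u|\le\rho|u|^2+CG$ on its complement, we get
\begin{equation}\label{elem}
\|\phi\|_2^2\le2\|\phi\|_\rho^2+CE^{2/3}\|\nabla\phi\|_2^2,\qquad
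\|(\rho-1)u\|_1\le C\big(E+\|\nabla u\|_2^2\big).
\end{equation}
An exponent $r\in(\frac32,2)$, close to $\frac32$ and depending only on $\gamma$, is fixed below. With $n_M=\|\rho1_{\{\rho>M\}}\|_r$ we have
\begin{equation}\label{split}
\|\phi\|_\rho^2\le M\|\phi\|_2^2+n_M\|\phi\|_{2r'}^2,\qquad 2r'=\frac{2r}{r-1}<6 .
\end{equation}

Fix a smooth, concave, nondecreasing $\chi$ with $\chi(x)=x$ for $x\le1$ and $\chi(x)=2$ for $x\ge3$. For $K\ge1$ define the following functions of $\rho$:
\[
g=K\chi(\sigma/K),\qquad b=\sigma-g,\qquad B=\rho\int_1^\rho\frac{b(x)}{x^2}\,\mathrm dx,\qquad\tilde g=\rho g'-g-\gamma .
\]
Then $|g|\le\min(|\sigma|,2K)$ and $|\tilde g|\le C|g|$. The functions $b,B\ge0$ vanish for $\sigma\le K$ and decrease as $K$ increases. Where $b>0$ we have $g\ge K$.

\begin{Lemma}\label{trunc}
With $C$ independent of $K$, we have $B\le Cb$, and $P\le CB$ where $\sigma\ge4K$. Moreover,
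\begin{equation}\label{enB}
\ddt\Big(\frac12\|u\|_\rho^2+\int B\Big)+a(u,u)\le\int g\dv u .
\end{equation}
\end{Lemma}
\begin{proof}
Since $b$ is nondecreasing, $B\le b\rho(1+K)^{-1/\gamma}\le Cb$ if $\sigma\le4K$. If $\sigma\ge4K$, then $B\le G\le C\sigma\le2Cb$. In this case $b(x)\ge\sigma(\rho)/4$ whenever $\sigma(x)\ge\frac34\sigma(\rho)$, which gives $B\ge c\sigma$. The function $\Gamma=G-B$ is affine for large $\rho$ and satisfies $\rho\Gamma'-\Gamma=g$. Hence $\ddt\int\Gamma=-\int g\dv u$, and \eqref{enB} follows from \eqref{weak}.
\end{proof}

\begin{Lemma}\label{bog}
For $0\le\delta\le1$ let $\cB_\delta=-\nabla(\delta^2-\Delta)^{-1}$ and $\cA_\delta\phi=\cB_\delta(\dv(g\phi)+\tilde g\dv\phi)$. Then
\[
\partial_t\cB_\delta g=-\gamma\cB_\delta\dv u-\cA_\delta u .
\]
Uniformly in $\delta$ and $K$, we have $\|\nabla\cB_\delta g\|_m\le C_m\|g\|_m$ for $2\le m<\infty$, $\|\cB_\delta g\|_\infty\le C_m(\|g\|_2+\|g\|_m)$ for $m>3$, and
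\[
\|\cA_\delta\phi\|_l\le C\big(\|g\phi\|_l+\|g\nabla\phi\|_{\frac{3l}{3+l}}\big)\le C\|g\|_m\|\nabla\phi\|_2,\qquad2\le l\le6,\quad\frac1m=\frac1l-\frac16 .
\]
\end{Lemma}
\begin{proof}
The identity is \eqref{weak} with $\beta=g$. The operator $\nabla\cB_\delta$ is a Mikhlin multiplier, and the kernel of $\cB_\delta$ is bounded by $C|x|^{-2}$. The estimates follow from the inequalities of H\"older and Hardy--Littlewood--Sobolev.
\end{proof}

Call a field $v$ \emph{admissible} on a bounded interval $I$ if $v\in L^\infty(I;W^{1,m})$ for all $2\le m<\infty$, $\dv v$ is bounded, and $v_t\in L^2(I;L^2\cap L^6)$.

\begin{Lemma}\label{test}
If $n_2\in L^1(I)$ and $v,\tilde v$ are admissible, then
\[
\ddt(u,v)_\rho=(u,\dot v)_\rho-a(u,v)+\int\sigma\dv v,\qquad
\ddt(v,\tilde v)_\rho=(\dot v,\tilde v)_\rho+(v,\dot{\tilde v})_\rho .
\]
\end{Lemma}
\begin{proof}
By \eqref{split}, for a sufficiently large $m$,
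\[
\|\dot v\|_\rho\le C(1+n_2)^{1/2}\big(\|v_t\|_{L^2\cap L^6}+\|u\|_{H^1}\|\nabla v\|_{L^2\cap L^m}\big)\in L^1(I).
\]
Also $\sigma\in L^\infty(I;L^1+L^2)$. So we may test \eqref{ns} with mollified and truncated fields and pass to the limit by dominated convergence.
\end{proof}

\section{A priori estimates}\label{sec3}

\subsection{Higher integrability of the density}

We begin with the test function. The variational argument adapts Gangbo's proof of polar factorization \cite{Gangbo}.

\begin{Lemma}\label{convex}
Let $A\subset\R^4$ be compact, $\Lambda>0$, and let $\K\ge I$ be a symmetric matrix. There is $\Psi\in C^{1,1}(\R^4)$ with $-I\le D^2\Psi\le\K$ such that $O=\{\Psi\ne0\}$ and $H=I+D^2\Psi$ satisfy
\[
|O|\le16\Lambda|A|,\qquad|\Psi|+|\nabla\Psi|^2\le C(\Lambda|A|)^{1/2},
\]
\begin{equation}\label{alt}
\det H\ge\Lambda\quad\text{or}\quad\tr(\K^{-1}H)\ge1\qquad\text{at almost every point of }A .
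\end{equation}
The constant $C$ is absolute.
\end{Lemma}
\begin{proof}
For a convex $\Phi:\R^4\to\R$ let $\Phi^*$ be its Legendre transform and
\[
\Phi_\K(X)=\min_Y\Big\{\Phi(Y)+\tfrac12\K(X-Y)\cdot(X-Y)\Big\}
\]
its Moreau envelope. We recall that $0\le D^2\Phi_\K\le\K$ and $(\Phi_\K)^*(\xi)=\Phi^*(\xi)+\frac12\K^{-1}\xi\cdot\xi$. The minimizer is $Y(X)=X-\K^{-1}\nabla\Phi_\K(X)$, and the fibre of the map $Y$ over $Y_0$ is the convex set $Y_0+\K^{-1}\partial\Phi(Y_0)$. For $Q=|X|^2/2$ the envelope $Q_\K$ is quadratic, with Hessian between $\frac12I$ and $I$.

Among convex $\Phi\le Q$ we minimize
\[
\mathcal J(\Phi)=\Lambda\int_A(\Phi_\K-Q_\K)+\int_{\R^4}(\Phi^*-Q).
\]
Let $d=\sup(Q-\Phi)$. Since $(\Phi^*-Q)(\xi)\ge\big((Q-\Phi)(X)-\frac12|\xi-X|^2\big)_+$ for each $X$, the second term is at least $cd^3$. The first is finite and at least $-\Lambda|A|d$. As $\mathcal J(Q)=0$, we may assume $d\le C(\Lambda|A|)^{1/2}$. A minimizer $\Phi$ exists by local uniform compactness and Fatou's lemma.

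Set $\Psi=\Phi_\K-Q_\K$. Then $-d\le\Psi\le0$ and $-I\le D^2\Psi\le\K$, whence $|\nabla\Psi|^2\le2|\Psi|$. The competitor $(\max(\Phi^*-\eta,Q))^*$ is at most $\Phi+\eta$, so $\int\min(\Phi^*-Q,\eta)\le\eta\Lambda|A|$. Letting $\eta\to0$ gives $|\{\Phi^*>Q\}|\le\Lambda|A|$. If $\Psi(X)<0$, then $\Phi^*>Q$ at the point $\nabla Q_\K(X)$. Hence $|O|\le16\Lambda|A|$.

Next take $0\le\zeta\in C_c(\R^4)$ and the competitor $(\Phi-\eta\zeta)^{**}$. Its envelope is at most $\Phi_\K-\eta\,\zeta\circ Y$. Its transform is $(\Phi-\eta\zeta)^*$, whose derivative at $\eta=0$ equals $\zeta(\nabla\Phi^*)$ wherever $\Phi^*$ is differentiable. The difference quotients are bounded and have a common compact support. Therefore $\Lambda\int_A\zeta\circ Y\le\int\zeta(\nabla\Phi^*)$, and so
\[
\Lambda|A'|\le|\partial\Phi(Y(A'))|\qquad\text{for compact }A'\subset A .
\]
If $DY(X)$ exists and is invertible, the convex fibre through $X$ is a point, so $\partial\Phi(Y(X))=\{\nabla\Phi_\K(X)\}$. For $A'$ consisting of such points, the area formula gives $\Lambda|A'|\le\int_{A'}\det D^2\Phi_\K$. At almost every other point $\K^{-1}D^2\Phi_\K$ has the eigenvalue $1$. Since $H\ge D^2\Phi_\K\ge0$, this proves \eqref{alt}.
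\end{proof}

\begin{Lemma}\label{dense}
Let $\gamma>27/22$. Let $I$ be an interval of length $\ell$ whose concentric triple $I^*$ lies in $(0,\infty)$, and put $\Omega=I^*\times\R^3$. Suppose that $M\ge1$, $0<\omega\le\ell^4$, $|\Omega\cap\{\rho>M\}|\le N_1\omega$, and
\begin{equation}\label{hyp}
\iint_O\big(P+\rho|u|^2+M^{-\gamma}|\nabla u|^2\big)\le N_1M^\gamma\omega\qquad\text{for all }O\subset\Omega\text{ with }|O|\le\omega .
\end{equation}
If $r>\frac32$ is close enough to $\frac32$, depending on $\gamma$, then $\int_In_M^r\,\mathrm dt\le C(N_1)M^r\omega$.
\end{Lemma}
\begin{proof}
The system \eqref{ns} is invariant under
\[
(t,x,\rho,u)\mapsto\big(M^\gamma t,\ M^{\frac{\gamma+1}2}x,\ \rho/M,\ M^{\frac{1-\gamma}2}u\big).
\]
This multiplies $\omega$ by $M^{(5\gamma+3)/2}\le M^{4\gamma}$ and $\ell^4$ by $M^{4\gamma}$. The far-field value of $\rho$ will not be used, so we may take $M=1$.

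Suppose that for some $m\ge\gamma$ and some interval $I'\subset I^*$,
\begin{equation}\label{Lm}
\iint_{(I'\times\R^3)\cap\{\rho>1\}}\rho^m\le C\omega .
\end{equation}
This is true for $m=\gamma$ and $I'=I^*$. Let $I''\subset I'$ be at distance $c\ell$ from $\partial I'$. We claim that for $R\ge1$,
\begin{equation}\label{tail}
\big|(I''\times\R^3)\cap\{R<\rho\le2R\}\big|\le C\omega R^{-\gamma}\kappa^{-1},\qquad\kappa=R^{\frac m{3m+1}} .
\end{equation}
Then \eqref{Lm} holds on $I''$ with any exponent below $\gamma+\frac m{3m+1}$. For $m\le\frac32$ the gain is
\[
\gamma+\frac m{3m+1}-m\ge\gamma+\frac3{11}-\frac32=\gamma-\frac{27}{22}>0 ,
\]
so finitely many steps prove the lemma.

To prove \eqref{tail}, let $D\ge1$ be a constant to be chosen and put $\Lambda=R^\gamma/(16D)$. We may assume that $R$ is so large that $\Lambda>1$ and $\kappa>4$. Suppose that the set in \eqref{tail} contains a compact set $A$ on which $u$ is bounded, with $|A|=D\omega R^{-\gamma}\kappa^{-1}$. Define $v_0\ge1$ by $v_0^2=\kappa^{1-1/m}$, so that $v_0^2R=\kappa^4$. In the variables $X=(v_0t,x)$ the tensor
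\[
\M=\rho\,(v_0,u)\otimes(v_0,u)+P\operatorname{diag}(0,1,1,1)\ge0
\]
satisfies $\dv_X\dv_X\M=\nu\Delta_x\dv u$ and $\det\M=v_0^2\rho P^3$. Take $\K=\operatorname{diag}(\kappa_0,\kappa,\kappa,\kappa)$, with $\kappa_0\ge\kappa$ so large that $\M\ge\frac12\kappa R^\gamma\K^{-1}$ on $A$. This is possible because $\M\xi\cdot\xi=\rho(v_0\xi_0+u\cdot\xi')^2+P|\xi'|^2$ and $u$ is bounded on $A$.

Apply Lemma \ref{convex} in the variables $X$. Measuring sets again with $\mathrm dt\,\mathrm dx$, we get
\[
|O|\le\omega/\kappa,\qquad|\Psi|+|\nabla_X\Psi|^2\le C(v_0\omega)^{1/2}\le C(v_0\ell)^2 .
\]
Almost everywhere off $O$ we have $H=I$, which violates \eqref{alt}. Thus $A\subset O$ up to a null set. By \eqref{alt} and the inequality $\M:H\ge4(\det\M\det H)^{1/4}$,
\[
\M:H\ge\tfrac12D^{-1/4}\kappa R^\gamma\quad\text{a.e. on }A .
\]
Also $-3\le\Delta_x\Psi\le3\kappa$ and $\iint\Delta_x\Psi=0$, so $\iint|\Delta_x\Psi|^2\le18\kappa|O|\le18\omega$.

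Test the equation for $\M$ with $\vartheta(t)\Psi$, where $\vartheta$ is a cutoff in $I'$ equal to $1$ on $I''$. This is allowed since $\M\in L^1+L^\infty$, $\dv u\in L^2$, and $\Psi,\nabla\Psi,D^2\Psi\in L^1\cap L^\infty$. We have $|D^2(\vartheta\Psi)-\vartheta D^2\Psi|\le C1_O$. With $O'=O\cap(I'\times\R^3)$, and since $\M:H\ge0$,
\[
\tfrac12D^{3/4}\omega\le\iint_{O'}\vartheta\,\M:H\le C\iint_{O'}\big(v_0^2\rho+\rho|u|^2+P\big)+\nu\iint_{O'}|\dv u||\Delta_x\Psi| .
\]
By \eqref{Lm} and H\"older's inequality, $\iint_{O'}\rho\le C\omega\kappa^{-1+1/m}=C\omega v_0^{-2}$. Together with \eqref{hyp}, this bounds the right side by $C\omega$, with $C$ independent of $D$ and $R$. For large $D$ this is a contradiction, and \eqref{tail} follows.
\end{proof}

The energy inequality gives the hypotheses of Lemma \ref{dense} with $M=2$, $\omega=\ell^4$ and $N_1=C(\ell)$. Hence, in both cases of \eqref{H},
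\begin{equation}\label{n2}
n_2\in L^1_{\rm loc}(0,\infty),\qquad\sup_{t\ge2}\int_t^{t+1}n_2\le C .
\end{equation}
In particular Lemma \ref{test} is available.

\subsection{Decay of the energy}

\begin{Proposition}\label{decay}
Part (1) of Theorem \ref{thm2} holds. The convergence $E(t)\to0$ is uniform over all solutions with the same data and the same $N$.
\end{Proposition}
\begin{proof}
Let $k\ge1$ be a constant to be chosen, let $t$ be large compared with $k$, and put $\delta^2=k/t$ and $\bar E=E(t)$. Denote by $\langle\cdot\rangle$ the mean over $(t,2t)$. Then $\langle\|\nabla u\|_2^2\rangle\le C\bar E/t$ and $\langle n_2\rangle\le C$.

Take $K=1$ and $\phi=\cB_\delta g$. We have $\dv\phi=g-\delta^2(\delta^2-\Delta)^{-1}g$, and the last term is bounded by $C\delta^{3/2}\|g\|_2\le\frac12$. Therefore
\[
\int\sigma\dv\phi\ge\frac12\Big(\|(1-\Pi_\delta)g\|_2^2+\int b\Big).
\]
Lemma \ref{bog} and \eqref{split} give
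\[
\|\phi\|_\rho^2\le C\delta^{-2}\bar E,\qquad\|\nabla\phi\|_2^2\le C\bar E,\qquad\|\dot\phi\|_\rho\le C\delta^{-1}(1+n_2)^{1/2}\|\nabla u\|_2 .
\]
Integrating the first identity of Lemma \ref{test}, we obtain
\[
\Big\langle\int\sigma\dv\phi\Big\rangle\le C\bar E\Big(\frac1{\delta t}+\frac1{\sqrt t}+\frac1{\delta\sqrt t}\Big)\le Ck^{-1/2}\bar E .
\]
So there is $t'\in(t,2t)$ at which $n_2\le C$ and
\[
\|(1-\Pi_\delta)g\|_2^2+\int b+\delta^{-2}\|\nabla u\|_2^2\le Ck^{-1/2}\bar E .
\]
At this time $E\le C(\|g\|_2^2+\int b+\|u\|_{H^1}^2)$. Put $W=(\rho-1,\rho u)$. The functions $g-\gamma(\rho-1)$ and $u-\rho u$ have $L^1$ norm at most $C\bar E$, by \eqref{elem}. As $\|\Pi_\delta f\|_2^2\le C\delta^3\|f\|_1^2$, it follows that
\[
E(2t)\le C(k^{-1/2}+\delta^3)\bar E+C\|\Pi_\delta W(t')\|_2^2 .
\]

The pair $W$ solves the linearized system with a source:
\begin{equation}\label{lin}
\rho_t+\dv(\rho u)=0,\qquad(\rho u)_t-L(\rho u)+\gamma\nabla\rho=-\dv(\rho u\otimes u)-(\gamma-1)\nabla G-L((\rho-1)u).
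\end{equation}
The homogeneous system does not increase $\gamma|\widehat{\rho-1}|^2+|\widehat{\rho u}|^2$ at any frequency. For $|\xi|\le1$ the transform of the source is bounded by $C|\xi|(E+\|\nabla u\|_2^2)$. Duhamel's formula and a large choice of $k$ now give, for $t\ge t_1$,
\begin{equation}\label{rec}
E(2t)\le\frac1{16}E(t)+C\|\Pi_\delta W_0\|_2^2+Ct^{-5/2}\Big(1+\int_0^{2t}E\Big)^2 .
\end{equation}
The last term is $O(t^{-1/2})$, and $\|\Pi_\delta W_0\|_2\to0$ since $W_0\in L^1+L^2$. Hence $E(t)\to0$. If $\|\Pi_\delta W_0\|_2\le N_0\delta^s$, iterating \eqref{rec} gives $E\le Ct^{-\min(s,1/2)}$. For $s>\frac12$ the last term of \eqref{rec} is then $O(t^{-3/2})$, and a second iteration gives $E\le Ct^{-s}$.
\end{proof}

\subsection{Regularity for small energy}

\begin{Proposition}\label{small}
There are $\varepsilon_0>0$, $p>3$ and $C_*$, depending only on $\mu,\lambda,\gamma,N$, with the following property. If $E(t)\le\varepsilon_0$ for all $t>0$, then \eqref{reg} holds with $T_*=2$.
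\end{Proposition}

In the rest of this section $E\le1$. Set
\[
\ep=\frac{\gamma-1}{40\gamma},\qquad\alpha=2-5\ep,\qquad p=3+\ep,
\]
and for $j=0,1,2,\dots$
\[
\tau=2^{-j},\qquad K=\tau^{-1+3\ep},\qquad\ell=\tau^{1-4\ep},\qquad M=(1+K)^{1/\gamma},\qquad n=n_M .
\]
The index $j$ is omitted when possible, and a prime on an indexed object refers to the index $j+1$. The functions $g,b,B$ are taken with this $K$. Let
\[
J=(1+\tau^4\Delta^2)^{-1},\qquad\fa(\phi,\psi)=a(\phi,\psi)+\tau^4a(\Delta\phi,\Delta\psi),
\]
so that $\fa(J\phi,\psi)=a(\phi,\psi)$.

Fix a time at which $n_2<\infty$. For $\psi\in D^1$ let $\cT\psi$ minimize $\|\psi-z\|_\rho^2+\tau\fa(z,z)$ over $z\in J\psi+H^3$. By \eqref{elem}, $\|\cdot\|_\rho^2+\tau\fa$ is equivalent to $\|\cdot\|_{H^3}^2$, uniformly in time. So $\cT$ is well defined and linear, and
\begin{equation}\label{EL}
(\psi-\cT\psi,\phi)_\rho=\tau\fa(\cT\psi,\phi)\qquad\text{for all }\phi\in H^3 .
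\end{equation}
If $\psi\in H^1$, then $\cT\psi\in H^3$ and $\|\cT\psi\|_\rho\le\|\psi\|_\rho$. Comparison with $0$ and with $J\psi$ gives
\begin{equation}\label{cmp}
\|\psi-\cT\psi\|_\rho^2+\tau\fa(\cT\psi,\cT\psi)\le\min\big\{\|\psi\|_\rho^2,\ \|(1-J)\psi\|_\rho^2+\tau a(\psi,\psi)\big\}.
\end{equation}
We now define
\begin{gather*}
q=\nu^{-1}\cB_0g,\qquad U=u-q,\qquad z=\cT U,\qquad v=q+z,\qquad w=u-v=U-z,\\
y=\cT w,\qquad h=w-y,\qquad\cE=\frac12\|w\|_\rho^2+\int B .
\end{gather*}
Note that $\dv q=g/\nu$, $a(q,\phi)=\int g\dv\phi$ and $w\in H^1$. Comparing $z$ with $-Jq$, and using $B\le G$, we find
\begin{equation}\label{base}
\cE_j+\|\nabla z_j\|_2^2+\|\nabla v_j\|_2^2\le C_jE .
\end{equation}

\begin{Lemma}\label{ident}
Let $f[\phi]=\phi\cdot\nabla v-\nu^{-1}(\gamma\cB_0\dv\phi+\cA_0\phi)$. In the sense of distributions in time,
\begin{equation}\label{id}
\ddt\cE+a(U,h)+\int b\dv(v+y)\le-(f[u],h)_\rho-(w,u\cdot\nabla y)_\rho .
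\end{equation}
\end{Lemma}
\begin{proof}
By Lemma \ref{bog}, $q_t\in L^2_{\rm loc}(L^2\cap L^6)$ and $(1-J)q$ is admissible. The field $\tilde z=z+Jq\in H^3$ solves
\[
(\tilde z,\phi)_\rho+\tau\fa(\tilde z,\phi)=(u-(1-J)q,\phi)_\rho+\tau\int g\dv\phi\qquad(\phi\in H^3).
\]
The form on the left is Lipschitz in time, by the continuity equation. The right side belongs to $H^1_{\rm loc}(H^{-3})$, by Lemma \ref{test} and \eqref{weak}. Here we use $H^3\subset W^{1,\infty}$ and $\rho1_{\{\rho>2\}}\in L^\infty(L^{6/5})$, which follows from \eqref{H}. Hence $z_t\in L^2_{\rm loc}(H^3)$, the field $v$ is admissible, and $\dot v=z_t+f[u]$.

Combining \eqref{enB} with Lemma \ref{test} gives
\begin{equation}\label{rel}
\ddt\cE+a(U,w)+\int b\dv v\le-(z_t,w)_\rho-(f[u],w)_\rho .
\end{equation}
Next we differentiate $(w,\phi)_\rho=\tau\fa(z,\phi)$ for fixed $\phi\in H^3$:
\[
(z_t,\phi)_\rho+\tau\fa(z_t,\phi)=(w,u\cdot\nabla\phi)_\rho-a(U,\phi)+\int b\dv\phi-(f[u],\phi)_\rho .
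\]
For almost every $t$ this holds for all $\phi\in H^3$, and we take $\phi=y$. By \eqref{EL} the left side is then $(z_t,w)_\rho$. Substitution in \eqref{rel} gives \eqref{id}.
\end{proof}

The next lemma concerns a single time. From now on $C$ is independent of $j$ and $k$.

\begin{Lemma}\label{static}
Suppose that $\cE_j\le\tau_j^\alpha$ for $0\le j\le k$. Then for $0\le j\le k+1$,
\begin{gather}
\int_{\{\rho>M\}}P\le C\tau^\alpha,\qquad\|g\|_2+\|g\|_p\le C,\qquad\|g\|_4^4\le CK^3\tau^\alpha,\label{s1}\\
M\le C\tau^{-1+32\ep},\qquad\|\rho1_{\{\rho>M\}}\|_1\le C\tau^{2+32\ep},\label{s2}\\
\|(1-J)\phi\|_\rho^2\le C\min\big\{\tau^{1+32\ep}\fa(\phi,\phi),\ (\tau^{1+32\ep}+n)\|\nabla\phi\|_2^2\big\},\label{s3}\\
\|w\|_\rho^2\le C\tau^\alpha,\qquad\|\nabla z\|_\infty+\|\nabla y\|_\infty\le C\tau^{-2+16\ep}\|w\|_\rho\le C\tau^{-1+13\ep},\label{s4}\\
\|v\|_{H^1}+\|v\|_{W^{1,p}}\le C.\label{s5}
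\end{gather}
Moreover, for $0\le j\le k$,
\begin{equation}\label{s6}
\|w'\|_\rho\le\Big(\frac12+C\tau^\ep\Big)\|w\|_\rho+C(\tau+n)^{1/2}\|\nabla w\|_2+C\tau .
\end{equation}
\end{Lemma}
\begin{proof}
Let $\beta=\alpha/(1-3\ep)$, so that $2+\ep<\beta<3$ and $K^{-\beta}=\tau^\alpha$. By Lemma \ref{trunc} and the energy bound, $\int_{\{\sigma>x\}}P\le Cx^{-\beta}$ for $1\le x\le2K_{k+1}$. This gives \eqref{s1}. Since $1/\gamma=1-40\ep$, \eqref{s2} follows.

For \eqref{s3} we use $\|(1-J)\phi\|_2\le\tau\|\nabla\phi\|_2$ on $\{\rho\le M\}$. On $\{\rho>M\}$ we use either $\|(1-J)\phi\|_{2r'}\le C\|\nabla\phi\|_2$ or
\[
\|(1-J)\phi\|_\infty^2\le C\|\nabla\phi\|_2^{3/2}\|\nabla^3\phi\|_2^{1/2}\le C\tau^{-1}\fa(\phi,\phi).
\]

Now let $j\le k$, and put $d=q'-q$ and $e=z-\cT'z\in H^3$. Since $U'=z+w-d$,
\begin{equation}\label{two}
w'=e+(1-\cT')(w-d),\qquad z'-z=-e+\cT'(w-d).
\end{equation}
From $0\le g'-g\le\min(b,2K')$ we get $\|d\|_2^2\le C\|g'-g\|_{6/5}^2\le CK^{1/3}\tau^{5\alpha/3}\le C\tau^{3-9\ep}$. Also $\|d\|_\infty\le C$ by \eqref{s1}. Hence $\|d\|_\rho\le C\tau$ by \eqref{s2}.

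To estimate $e$, we use \eqref{EL} at both scales and the identity $J(J')^{-1}=1-\frac{15}{16}(1-J)$:
\[
\|e\|_\rho^2+\tau'\fa'(e,e)=\tau'\fa'(z,e)=\tau'\fa\big(z,J(J')^{-1}e\big)=\tfrac12\big(w,\,e-\tfrac{15}{16}(1-J)e\big)_\rho .
\]
By \eqref{s3} and $\fa\le16\fa'$, this implies
\begin{equation}\label{gain}
\|e\|_\rho^2+\tau'\fa'(e,e)\le\tfrac14(1+C\tau^{32\ep})\|w\|_\rho^2 .
\end{equation}
Now \eqref{two}, \eqref{gain} and \eqref{cmp} yield \eqref{s6}, and also
\begin{equation}\label{diff}
\|w'\|_\rho^2+\tau\|\nabla(z'-z)\|_2^2\le C\tau^\alpha .
\end{equation}

By \eqref{EL}, $-Lz=\tau^{-1}J(\rho w)$ and $-Ly=\tau^{-1}J(\rho h)$, where $\|h\|_\rho\le\|w\|_\rho$. The function $|\xi|^{-1}(1+\tau^4|\xi|^4)^{-1}$ has $L^2$ norm $C\tau^{-1/2}$ and $L^1$ norm $C\tau^{-2}$. Splitting $\rho$ at the level $M$, we obtain
\[
\|\nabla z\|_\infty+\|\nabla y\|_\infty\le C\tau^{-1}\big(\tau^{-1/2}M^{1/2}+\tau^{-2}\|\rho1_{\{\rho>M\}}\|_1^{1/2}\big)\|w\|_\rho ,
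\]
which gives \eqref{s4}. Interpolating between \eqref{diff} and \eqref{s4},
\[
\|\nabla(z'-z)\|_p^p\le C\tau^{1-5\ep}\tau^{-(1+\ep)(1-13\ep)}\le C\tau^{7\ep}.
\]
Summing over the scales, and using \eqref{base} for $j=0$, we see that $\nabla z$ is bounded in $L^2\cap L^p$. So is $\nabla q$, by \eqref{s1}. Finally $\|v\|_\rho\le\|u\|_\rho+\|w\|_\rho\le C$, and \eqref{elem} gives \eqref{s5}.
\end{proof}

\begin{Lemma}\label{dyn}
Suppose that the hypothesis of Lemma \ref{static} holds on a time interval, and that $k$ is large. Then on this interval, for $j=k$ and $j=k+1$,
\begin{equation}\label{main}
\ddt\cE+\frac14a(w,w)+\frac K{2\nu}\int b\le C\big(\tau+\tau^{-5\ep}n\big).
\end{equation}
\end{Lemma}
\begin{proof}
We estimate the terms of \eqref{id}. Write
\[
\mathcal R=\tau+n+(\tau^{-1+13\ep}+\tau^{-2}n)\|w\|_\rho^2 .
\]
By \eqref{s4}, $\mathcal R\le C(\tau+\tau^{-5\ep}n)$. We shall use $\|y\|_\rho,\|h\|_\rho\le\|w\|_\rho$ and $\tau\fa(y,y)\le\|w\|_\rho^2$.

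\emph{The pressure term.} Where $b>0$, \eqref{s4} gives
\[
\dv(v+y)=\frac g\nu+\dv(z+y)\ge\frac K\nu-C\tau^{-1+13\ep}\ge\frac K{2\nu}
\]
for large $k$.

\emph{The viscous term.} By \eqref{EL}, $a(z,h)=\tau^{-1}(w,Jh)_\rho$ and $a(w,y)=\tau^{-1}(h,Jw)_\rho$. Hence
\[
a(U,h)=a(w,w)+\tau^{-1}\big[(w,(1-J)y)_\rho-(y,(1-J)w)_\rho\big].
\]
Apply the first bound in \eqref{s3} to $y$ and the second to $w$. This gives $a(U,h)\ge\frac34a(w,w)-C\mathcal R$.

\emph{The transport term.} By \eqref{s2} and \eqref{s4},
\[
\|\nabla y\|_\rho\le M^{1/2}\|\nabla y\|_2+C\tau^{1+16\ep}\|\nabla y\|_\infty\le C\tau^{-1+16\ep}\|w\|_\rho .
\]
Since $u=v+w$ and $\|v\|_\infty\le C$,
\[
|(w,u\cdot\nabla y)_\rho|\le C\|w\|_\rho\|\nabla y\|_\rho+\|\nabla y\|_\infty\|w\|_\rho^2\le C\mathcal R .
\]

\emph{The term $f[u]=f[v]+f[w]$.} Interpolation and Lemma \ref{bog} give
\[
\|g\|_3+\|\nabla v\|_3\le C,\qquad\|g\|_6+\|\nabla v\|_6\le C\tau^{-1/2},\qquad\|g\|_m+\|\nabla v\|_m\le C_m\tau^{-1}\quad(3\le m<\infty).
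\]
Using Lemma \ref{bog} again, we deduce
\begin{gather*}
\|f[v]\|_2+\|f[v]\|_3\le C,\qquad\|f[v]\|_6\le C\tau^{-1/2},\\
\|f[w]\|_2\le C\|w\|_{H^1},\qquad\|f[w]\|_{2r'}\le C\tau^{-1}\|w\|_{H^1}.
\end{gather*}
On $\{\rho\le M\}$ we have $\rho\le1+|g|$, so $\|f[v]\|_\rho^2\le C(1+n/\tau)$. Moreover $\|h\|_\rho^2\le C(\tau+n)\|\nabla w\|_2^2$ by \eqref{cmp} and \eqref{s3}. Therefore
\[
|(f[v],h)_\rho|\le C\|h\|_\rho+C(n/\tau)^{1/2}\|w\|_\rho\le\tfrac14a(w,w)+C\mathcal R .
\]
Finally, by \eqref{split} and \eqref{elem},
\[
|(f[w],h)_\rho|\le C(M+\tau^{-2}n)^{1/2}\big(\|\nabla w\|_2+\|w\|_\rho\big)\|w\|_\rho\le\tfrac14a(w,w)+C\mathcal R .
\]
Inserting these estimates in \eqref{id} proves \eqref{main}.
\end{proof}

\begin{Lemma}\label{induct}
If $E\le\varepsilon_0$ and $\varepsilon_0$ is small enough, then $\|\sigma\|_{L^2\cap L^p}+\|u\|_{H^1\cap W^{1,p}}\le C$ for $t>1$.
\end{Lemma}
\begin{proof}
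Let $k_0$ be large, $t_{k_0}=0$ and $t_{k+1}=t_k+2\ell_k$. We may assume that $t_k\le1$ for all $k$. We prove by induction on $k\ge k_0$ that for almost every $t>t_k$,
\begin{equation}\label{ind}
\cE_j(t)\le\tau_j^\alpha\quad(0\le j\le k),\qquad\int_t^{t+\ell_k}a(w_k,w_k)\le8\tau_k^\alpha .
\end{equation}
Once $k_0$ is fixed, the case $k=k_0$ follows from \eqref{base} and \eqref{weak} by choosing $\varepsilon_0$ small. Assume \eqref{ind} for some $k$. Unprimed objects now have index $k$.

\emph{Step 1: the dense part.} Let $I\subset(t_k+\ell,\infty)$ have length $\ell$. We claim that
\begin{equation}\label{nbound}
\int_In\le C\ell\tau^{1+5\ep}.
\end{equation}
In the second case of \eqref{H}, interpolation with \eqref{s2} gives $\|\rho1_{\{\rho>M\}}\|_{3/2}\le C\tau^{1+16\ep}$. The same interpolation gives \eqref{nbound} if $r$ is close to $\frac32$.

In the first case we apply Lemma \ref{dense} with $\omega=\ell\tau^\alpha/K=\tau^{4-12\ep}\le\ell^4$. The bound for $|\Omega\cap\{\rho>M\}|$ follows from \eqref{s1}. Let $O\subset\Omega$ and $|O|\le\omega$. By \eqref{s1}, \eqref{s4} and \eqref{s5}, $\iint_O(P+\rho|u|^2)\le CK\omega$. By \eqref{ind}, \eqref{s4} and the $L^4$ bound in \eqref{s1},
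\[
\iint_O|\nabla w|^2\le C\tau^\alpha\le CK^2\omega,\qquad\iint_O|\nabla z|^2\le CK^2\omega,\qquad
\iint_O|\nabla q|^2\le C\omega^{1/2}(\ell K^3\tau^\alpha)^{1/2}=CK^2\omega .
\]
So \eqref{hyp} holds, and
\[
\ell^{-1}\int_In\le CM(\tau^\alpha/K)^{1/r}\le C\tau^{-1+32\ep+(3-8\ep)/r}.
\]
For $r$ close to $\frac32$ this proves \eqref{nbound}.

\emph{Step 2: the next scale.} Let $t>t_{k+1}$ and $I=(t-\ell,t)$. Since $n'\le n$, \eqref{nbound} shows that for both $j=k$ and $j=k+1$ the right side of \eqref{main} has integral at most $C\ell\tau=C\tau^{\alpha+\ep}$ over $I$. With $j=k$ we obtain
\[
\int_I\Big(a(w,w)+K\int b\Big)\le C\tau^\alpha .
\]
As $K\ell=\tau^{-\ep}$ and $\tau K\le1$, there is a set of times $\bar t\in I$ of positive measure at which
\[
\tau a(w,w)+\int b\le C\tau^{\alpha+\ep},\qquad n\le C\tau .
\]
At such a time, \eqref{s6} and $B'\le B\le Cb$ give $\cE_{k+1}(\bar t)\le(\frac14+C\tau^{\ep/2})\tau^\alpha$. Integrating \eqref{main} with $j=k+1$ from $\bar t$ to $t$, we get
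\[
\cE_{k+1}(t)\le\Big(\frac14+C\tau^{\ep/2}\Big)\tau^\alpha\le2^{-\alpha}\tau^\alpha=\tau_{k+1}^\alpha
\]
if $k_0$ is large, because $\alpha<2$. Integrating the same inequality over $(t,t+\ell_{k+1})$ gives
\[
\frac14\int_t^{t+\ell_{k+1}}a(w',w')\le\tau_{k+1}^\alpha+C\tau^{\alpha+\ep}\le2\tau_{k+1}^\alpha .
\]
This completes the induction.

For $t>1$, \eqref{ind} gives $\int_t^{t+1}\|w_k\|_{H^1}^2\le C\tau_k^\alpha/\ell_k\to0$. We conclude by letting $k\to\infty$ in \eqref{s1} and \eqref{s5}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
It remains to bound $\rho$. Let $t>1$ and $\psi=\Delta^{-1}\dv(\rho u)$. By Lemma \ref{induct}, $u$ is bounded in $L^2\cap C^{1-3/p}$ and $\rho u$ is bounded in $L^2\cap L^p$. Hence $\psi$ is bounded. With $R_{ij}=\partial_i\partial_j\Delta^{-1}$ put
\[
Z[\varphi]=u_iR_{ij}(\varphi u_j)-R_{ij}(\varphi u_iu_j).
\]
The momentum equation gives $\psi_t=\nu\dv u-\sigma-R_{ij}(\rho u_iu_j)$, so $\psi_t,\nabla\psi\in L^\infty(L^p)$. For $\theta=\nu\log\rho+\psi$ we obtain, in renormalized form,
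\begin{equation}\label{theta}
\dot\theta=Z[\rho]-\sigma .
\end{equation}
The kernel of the commutator is bounded by $C|u(x)-u(y)||x-y|^{-3}$. Thus
\begin{equation}\label{Z}
\|Z[\varphi]\|_2\le C\|\varphi\|_2,\qquad\|Z[\varphi]\|_\infty\le C\|\varphi\|_\infty\|u\|_{L^2\cap L^\infty}.
\end{equation}

Let $\Lambda(t)=\Lambda_0+(t-1)^{-1}$ and $S(t)=\{\theta>\nu\log\Lambda\}$. Since $\psi$ is bounded, there is $C_1$ with $\{\rho>C_1\Lambda\}\subset S\subset\{\rho>\Lambda/C_1\}$. For large $\Lambda_0$ the set $S$ has finite measure. As $\rho,\nabla u\in L^p_{\rm loc}$, the DiPerna--Lions commutator lemma \cite{DL} justifies the chain rule
\[
\ddt\int\rho\,(\theta-\nu\log\Lambda)_+=\int_S\rho\,\big(Z[\rho]-\sigma-\nu\Lambda_t/\Lambda\big).
\]
Write $\rho=\min(\rho,C_1\Lambda)+(\rho-C_1\Lambda)_+$ inside $Z$. Apply the $L^\infty$ bound in \eqref{Z} to the first part and the $L^2$ bound to the second, which is supported in $S$. Since $|\Lambda_t|/\Lambda\le\Lambda\le C_1\rho$ on $S$, the right side is at most $\int_S\rho(C\rho+1-\rho^\gamma)$. This is nonpositive if $\Lambda_0$ is large.

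The integral on the left is at most $C\int_{\{\rho>\Lambda/C_1\}}\rho^2$. This tends to $0$ as $t\downarrow1$, because $\sigma$ is bounded in $L^p$. So the integral vanishes for all $t>1$, and $\rho\le C_1\Lambda(t)$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm2}]
Part (1) is Proposition \ref{decay}. It provides a time $t_0$, independent of the particular solution, with $E(t_0)\le\varepsilon_0$. Proposition \ref{small}, applied after a translation in time, gives part (2) with $T_*=t_0+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A classical solution is a finite-energy weak solution, so Theorem \ref{thm2} applies. Constants may now depend on the solution. Put $\varrho=\rho-1$. We say that a function of time tends to zero \emph{in the mean} if the integral of its modulus over $(t,t+1)$ tends to zero.

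\emph{Step 1: uniform convergence of the density.} By \eqref{reg}, \eqref{elem} and interpolation, $\|u\|_{L^2\cap L^\infty}\to0$. Hence $\|\psi\|_\infty\to0$, and $\|Z[\rho]\|_\infty\to0$ by \eqref{Z}. Along particle paths, \eqref{theta} reads
\[
\dot\theta=1-e^{\gamma(\theta-\psi)/\nu}+Z[\rho].
\]
Given $\eta>0$, for large $t$ the right side is at most $-c(\eta)$ when $\theta\ge\eta$, and at least $c(\eta)$ when $\theta\le-\eta$. On bounded time intervals $\theta$ is bounded, since $\inf\rho_0>0$ and $u$ is Lipschitz. Therefore $\|\theta\|_\infty\to0$, and so $\|\varrho\|_\infty\to0$. This proves (1). It also shows that $E$ is comparable to $\|(\varrho,u)\|_2^2$.

\emph{Step 2: the acceleration.} We use the two standard estimates of Hoff \cite{Hoff} (see also \cite{HLX}), valid for any viscosities when $\rho$ is bounded:
\begin{gather*}
\ddt\Big(\frac12a(u,u)-\int\sigma\dv u\Big)+\|\dot u\|_\rho^2\le C\big(\|\nabla u\|_2^2+\|\nabla u\|_3^3\big),\\
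\ddt\|\dot u\|_\rho^2+\mu\|\nabla\dot u\|_2^2\le C\big(\|\nabla u\|_2^2+\|\nabla u\|_4^4\big).
\end{gather*}
The first comes from testing the momentum equation with $\dot u$. The second comes from applying $\partial_t+\dv(u\,\cdot)$ to it and then testing with $\dot u$.

By the energy inequality and \eqref{reg}, $\|\nabla u\|_2^2+\|\nabla u\|_3^3\to0$ in the mean. Multiplying the first estimate by a cutoff in time, we get $\|\dot u\|_2^2\to0$ in the mean. The field $\bar U=u-\nu^{-1}\cB_0\sigma$ solves $L\bar U=\rho\dot u$. Hence
\[
\|\nabla u\|_4^4\le\|\nabla u\|_3^2\|\nabla u\|_6^2\le C\big(\|\dot u\|_2^2+\|\sigma\|_6^2\big).
\]
The second estimate now shows that $\varphi=\|\dot u\|_{H^1}$ satisfies $\varphi^2\to0$ in the mean. By elliptic regularity, $\|\nabla\bar U\|_{C^{1/2}}\le C\varphi$.

\emph{Step 3: the Lipschitz norm.} Let $\varpi(t,x)$ be the modulus of continuity of $\log\rho(t)$ at distance $x$, and put $\mathcal D(t)=\int_0^1\varpi(t,x)\,\mathrm dx/x$. The kernel of $\nabla\cB_0$ gives
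\[
\|\nabla u\|_\infty\le C\big(\varphi+\|\sigma\|_{L^2\cap L^\infty}+\mathcal D\big).
\]
Fix a large $T$ and let $V(t)=\int_T^t\|\nabla u\|_\infty$. Along particle paths, $\nu\ddt\log\rho=-\sigma-\nu\dv\bar U$. So the difference of the values of $\log\rho$ on two paths is damped at a fixed rate $c>0$, and is forced by at most $C\varphi\min(1,\text{distance})^{1/2}$. Two paths at distance $x$ at time $t$ were at distance at most $xe^{V(t)-V(t')}$ at time $t'$. Since $\int_0^1\min(1,xe^A)^{1/2}\,\mathrm dx/x=2+A$ for $A\ge0$,
\[
\mathcal D(t)\le C_Te^{-c(t-T)}(1+V(t))+C\int_T^te^{-c(t-t')}\varphi(t')\big(1+V(t)-V(t')\big)\,\mathrm dt' .
\]
Put
\[
\Gamma(t)=\int_T^te^{-c(t-t')}\varphi(t')\,\mathrm dt',\qquad V_1(t)=\int_T^te^{-c(t-t')}V_t(t')\,\mathrm dt' .
\]
Then $\Gamma\to0$, and $\sup\Gamma$ is as small as we wish if $T$ is large. By Fubini's theorem, the part of the integral containing $V(t)-V(t')$ is at most $V_1\sup\Gamma$. Hence, for large $T$,
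\begin{equation}\label{V}
V_t\le\frac c2V_1+C_Te^{-c(t-T)}(1+V)+\eta(t),
\end{equation}
where $\eta^2\to0$ in the mean. Since $c\int_T^tV_1\le V(t)$, integration and Gronwall's inequality give $V\le C(1+t)$. Then \eqref{V} and $(V_1)_t+cV_1=V_t$ show that $V_1\to0$. By \eqref{V} again, $\|\nabla u\|_\infty^2\to0$ in the mean.

\emph{Step 4: the $H^3$ norm.} Write the system as
\[
\varrho_t+\dv u=-u\cdot\nabla\varrho-\varrho\dv u,\qquad u_t-Lu+\gamma\nabla\varrho=\mathcal N,
\]
where $\mathcal N=-u\cdot\nabla u+(\rho^{-1}-1)Lu-\gamma(\rho^{\gamma-2}-1)\nabla\varrho$. Let
\[
X=\|\nabla^3(\varrho,u)\|_2,\qquad Y=\|\nabla^4u\|_2,\qquad\Xi=\|(\varrho,u)\|_\infty(X+Y)+\|\nabla u\|_\infty X .
\]
Recall Moser's inequality $\|\nabla^if_1\nabla^{3-i}f_2\|_2\le C(\|f_1\|_\infty\|\nabla^3f_2\|_2+\|f_2\|_\infty\|\nabla^3f_1\|_2)$ for $0\le i\le3$. Apply it to pairs chosen from $u$, $\nabla u$ and functions of $\varrho$. It bounds $\nabla^2\mathcal N$ and $\nabla^3\dv(\varrho u)-u\cdot\nabla\nabla^3\varrho$ in $L^2$ by $C\Xi$, and gives $\|\nabla^2\varrho_t\|_2\le CX$. Therefore
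\begin{gather*}
\frac12\ddt\big(\gamma\|\nabla^3\varrho\|_2^2+\|\nabla^3u\|_2^2\big)+\mu Y^2\le C\Xi(X+Y),\\
\ddt\int\nabla^2(1-\Pi_1)u\cdot\nabla\nabla^2\varrho+\gamma\|\nabla^3(1-\Pi_1)\varrho\|_2^2\le CX(Y+\Xi).
\end{gather*}
The high-frequency cross term is used as in \cite{GLY}. Add a small multiple of the second inequality to the first. Since $\|(\varrho,u)\|_\infty\to0$, we obtain a functional $\mathcal H$, comparable to $X^2$, such that for large $t$
\[
\ddt\mathcal H+c\mathcal H\le C\big(\|\nabla u\|_\infty+\|\nabla u\|_\infty^2\big)\mathcal H+C\|\nabla^3\Pi_1(\varrho,u)\|_2^2 .
\]
By Step 3, for every large $T$ and $t\ge T$,
\begin{equation}\label{X}
X(t)^2\le Ce^{-c(t-T)/2}X(T)^2+C\int_T^te^{-c(t-t')/2}\|\nabla^3\Pi_1(\varrho,u)(t')\|_2^2\,\mathrm dt',
\end{equation}
with $C$ independent of $T$. As $E\to0$, it follows that $\|(\varrho,u)\|_{H^3}\to0$. The small-data theorem (\cite{MN}, \cite[Theorem 1.1]{GW}) states that a solution that is small in $H^3$ at some time satisfies the bound in (2) from that time on. This proves (2).

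\emph{Step 5: decay rates.} Since $\varrho_0u_0\in L^1$, the assumption in (3) gives $\|\Pi_\delta W_0\|_2\le C\delta^s$ for $\delta\le1$. So $E\le C(1+t)^{-s}$, which is the case $k=0$.

For $|\xi|\le1$ the symbol of the semigroup of \eqref{lin} is bounded by $Ce^{-c|\xi|^2t}$ (see \cite{HZ}). The quantities $\rho u\otimes u$, $G$ and $\varrho u$ vanish to second order at $(\varrho,u)=0$. Their $L^1$ norms are thus at most $CE$, and those of their third derivatives are at most $CE^{1/2}X$. Duhamel's formula gives, for $t\ge1$,
\[
\|\nabla^3\Pi_1W(t)\|_2\le Ct^{-\frac{3+s}2}+Ct^{-\frac{11}4}\int_0^{t/2}E+C\int_{t/2}^t(1+t-t')^{-\frac54}(E^{1/2}X)(t')\,\mathrm dt' .
\]
The second term is at most $Ct^{-\frac74-\frac s2}$. Also $\|\nabla^3\Pi_1(\varrho u)\|_2\le CE^{1/2}X$. With $X_*(t)=\sup_{t'\le t}(1+t')^{\frac{3+s}2}X(t')$, we obtain
\[
(1+t)^{\frac{3+s}2}\|\nabla^3\Pi_1(\varrho,u)(t)\|_2\le C+CE(t/2)^{1/2}X_*(t).
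\]
Inserting this in \eqref{X} gives $X_*(t)\le C_T+CE(T/2)^{1/2}X_*(t)$. For large $T$ the last term is absorbed, so $X_*$ is bounded. This is the case $k=3$. The cases $k=1,2$ follow by interpolation.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Des} B. Desjardins, Regularity of weak solutions of the compressible isentropic Navier--Stokes equations, Comm. Partial Differential Equations 22 (1997), 977--1008.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.
\bibitem{FJN} E. Feireisl, B. J. Jin and A. Novotn\'y, Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system, J. Math. Fluid Mech. 14 (2012), 717--730.
\bibitem{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, J. Math. Fluid Mech. 3 (2001), 358--392.
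\bibitem{FP} E. Feireisl and H. Petzeltov\'a, Large-time behaviour of solutions to the Navier--Stokes equations of compressible flow, Arch. Ration. Mech. Anal. 150 (1999), 77--96.
\bibitem{Gangbo} W. Gangbo, An elementary proof of the polar factorization of vector-valued functions, Arch. Ration. Mech. Anal. 128 (1994), 381--399.
\bibitem{GLY} J. Gao, M. Li and Z. Yao, Optimal decay of compressible Navier--Stokes equations with or without potential force, arXiv:2108.02453.
\bibitem{GWY} J. Gao, Z. Wei and Z. Yao, The optimal decay rate of strong solution for the compressible Navier--Stokes equations with large initial data, arXiv:1911.04791.
\bibitem{GW} Y. Guo and Y. Wang, Decay of dissipative equations and negative Sobolev spaces, Comm. Partial Differential Equations 37 (2012), 2165--2208.
\bibitem{HHW} L. He, J. Huang and C. Wang, Global stability of large solutions to the 3D compressible Navier--Stokes equations, Arch. Ration. Mech. Anal. 234 (2019), 1167--1222.
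\bibitem{Hoff} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, J. Differential Equations 120 (1995), 215--254.
\bibitem{HZ} D. Hoff and K. Zumbrun, Multi-dimensional diffusion waves for the Navier--Stokes equations of compressible flow, Indiana Univ. Math. J. 44 (1995), 603--676.
\bibitem{HPZ} G. Hong, H. Peng and C. Zhu, Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$, arXiv:2611.25843.
\bibitem{HLX} X. Huang, J. Li and Z. Xin, Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier--Stokes equations, Comm. Pure Appl. Math. 65 (2012), 549--585.
\bibitem{Leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934), 193--248.
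\bibitem{Lions} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models, Oxford University Press, 1998.
\bibitem{LZ} Y. Liu and P. Zhang, Compactness from fractional momentum bounds and weak solutions of the compressible Navier--Stokes equations, arXiv:2611.27830.
\bibitem{MN} A. Matsumura and T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, J. Math. Kyoto Univ. 20 (1980), 67--104.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid II: singularity formation, Ann. of Math. 196 (2022), 779--889.
\bibitem{PS} Y.-F. Peng and X. Shi, Exponential decay for Lions--Feireisl's weak solutions to the barotropic compressible Navier--Stokes equations in 3D bounded domains, arXiv:1805.06352.
\bibitem{Schonbek} M. E. Schonbek, $L^2$ decay for weak solutions of the Navier--Stokes equations, Arch. Ration. Mech. Anal. 88 (1985), 209--222.
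\bibitem{Serre} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.
\bibitem{SX} X. Song and C. Xiong, Uniform exponential stability for finite energy weak solutions to the barotropic compressible Navier--Stokes equations with large potential external forces, arXiv:2610.35320.
\bibitem{Vishik} M. Vishik, Hydrodynamics in Besov spaces, Arch. Ration. Mech. Anal. 145 (1998), 197--214.
\bibitem{Wiegner} M. Wiegner, Decay results for weak solutions of the Navier--Stokes equations on $\R^n$, J. London Math. Soc. 35 (1987), 303--313.
\bibitem{WZ} G. Wu and X. Zhong, Long-time behavior to the 3D isentropic compressible Navier--Stokes equations, arXiv:2407.17439.
\end{thebibliography}

\end{document}
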